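\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{op}[prop]{Open problem}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for a single reversible reaction]{Finite-time blow-up for the reaction-diffusion system of a single reversible chemical reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One reversible chemical reaction, with mass-action kinetics and constant positive diffusion coefficients, defines a parabolic system for which global existence of classical solutions has been an open problem. We give a negative answer in every dimension $N\ge3$. We construct a reaction between five species such that, in any smooth bounded domain, some positive classical solution blows up in finite time. The proof has four ingredients. First, a slow autocatalytic species creates an imploding ignition front. Secondly, two further catalysts keep this front self-similar and prevent it from being an ellipsoid. Thirdly, the mixture left behind such a front is not uniform, and its diffusion drives the reaction backward, which renews the fuel at the centre. A fixed-point argument turns this mechanism into an exact self-similar solution. Finally, a gluing argument transfers it to bounded domains.
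\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The system}
Let $\alpha,\beta\in\N^n$ satisfy $\alpha_i\neq\beta_i$ for every $i$, and write $u^\alpha=\prod_iu_i^{\alpha_i}$. The concentrations of $n$ species which diffuse and take part in the reaction
\[
\alpha_1\mathsf C_1+\dots+\alpha_n\mathsf C_n\rightleftharpoons\beta_1\mathsf C_1+\dots+\beta_n\mathsf C_n
\]
are governed by
\begin{equation}\label{RD}
\partial_tu_i-d_i\Delta u_i=f_i(u):=(\beta_i-\alpha_i)\big(u^\alpha-u^\beta\big),\qquad 1\le i\le n,
\end{equation}
where $d_i>0$. In a smooth bounded domain $\Omega\subset\R^N$, we add
\begin{equation}\label{BC}
\partial_{\mathbf n}u=0\ \text{ on }\partial\Omega,\qquad u(0,\cdot)=U_0\ge0 .
\end{equation}
A bounded datum has a unique maximal solution. It is nonnegative and classical for $t>0$, and the entropy $\sum_i\int_\Omega u_i(\log u_i-1)$ does not increase.

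\subsection{The open question}
\emph{Is this solution always global?} The question is a central one in the survey of Michel Pierre \cite{P}. K\'evin Le Balc'h recalls it at the beginning of \cite{LB}, for exactly the system \eqref{RD}--\eqref{BC}, before proving controllability to a stationary state from data which are close to it in $L^\infty$.

We prove that the answer is no when $N\ge3$ (Theorems \ref{thm1} and \ref{thm2} below). Moreover, given $r<\infty$, the reaction can be chosen so that blow-up occurs from data which are arbitrarily close in $L^r$ to any nonnegative stationary state.

\subsection{Bibliographical comments}

\subsubsection{Global existence results}
For quadratic reactions, classical solutions are global in all dimensions. This is due to Cristina Caputo, Thierry Goudon and Alexis Vasseur \cite{CGV}, to Philippe Souplet \cite{So}, and to Klemens Fellner, Jeff Morgan and Bao Quoc Tang \cite{FMT}; see also \cite{BDD}. Cubic reactions are covered when $N=1$, see \cite{STY}. For higher orders, the known results require more assumptions, such as a triangular structure \cite{P}, close diffusion coefficients \cite{CDF}, or an added transport noise \cite{AKT}. Julian Fischer constructed global renormalized solutions for every reaction \cite{F}.

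\subsubsection{Blow-up results}
The closest earlier results are the examples of Michel Pierre and Didier Schmitt \cite{PS1,PS2}. They show that positivity and dissipation of mass do not prevent blow-up, even for growth just above quadratic. Their nonlinearities are fitted to an explicit singular solution and do not come from a reversible reaction. This approach is not available for \eqref{RD}, where the nonlinearity is determined by finitely many integers.

\subsubsection{Origin of the tools}
Our front is a spontaneous ignition wave in the sense of Yakov Zeldovich \cite{Z}. Separating the Taylor modes of degree at most two in similarity variables is classical for the semilinear heat equation, see Jean Bricmont and Antti Kupiainen \cite{BK}. Localizing a self-similar solution by adjusting finitely many unstable directions is also a known idea, see Charles Collot, Pierre Rapha\"el and J\'er\'emie Szeftel \cite{CRS}.

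\section{Definition and general properties of self-similar functions}

\subsection{Usual notations}
We fix $N\ge3$ and work with points $z=(t,x)\ne0$, $t\le0$. The spaces $C^s$ are H\"older spaces for the distance $|z-z'|=|x-x'|+|t-t'|^{1/2}$. We set
\[
\Sigma=\{t\le0,\ \tfrac12\le|t|+|x|^2\le2\},\qquad \Sigma_R=\Sigma\cap\{|x|\ge R\sqrt{|t|}\},\qquad \|v\|=\|v\|_{L^{2N}(\Sigma)} .
\]
A function $v$ has \emph{degree} $\sigma$ if $v(r^2t,rx)=r^\sigma v(t,x)$ for $r>0$. We identify it with its \emph{profile} $v(y)=v(-1,y)$. In particular $v(0)$ means $v(-1,0)$. Let $a\in(0,1/8)$ and
\[
\theta(t,x)=(|t|+|x|^2)^{-a}.
\]
If $v$ has degree $-2a$, the profile of $\partial_tv-d\Delta v$ is $(\cL_d+a)v$, where $\cL_d=-d\Delta+\frac12y\cdot\nabla$. The semigroup generated by $-\cL_d$ is
\[
S^d_\tau v(y)=\big(e^{d(1-e^{-\tau})\Delta}v\big)(e^{-\tau/2}y).
\]

Until Section \ref{sec:bounded}, all the unknowns are \emph{symmetric}: they depend only on $t$, $|x_1|$ and $|(x_2,\dots,x_N)|$. We denote by $v^{(j)}$ the Taylor term of degree $j$ of a profile at $y=0$, and we put $J_2v=v(0)+v^{(2)}$. Symmetric quadratic forms make up a space of dimension two. We set
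\[
\|v\|_{\cY}=\|v\|_{C^{1/2}(\Sigma)}+|J_2v|+\sup_{|y|\le1}|y|^{-3}|v(y)-J_2v(y)| .
\]
Up to a constant, this is an algebra norm. We call $\cY$ the Banach space of symmetric functions of degree $-2a$ for which it is finite.

\subsection{Linear estimates}
Let $\rho$ have degree $-2-2a$ and be bounded on $\Sigma$. For $d\ge0$, the function
\[
\cM_d\rho(t)=\int_{-\infty}^te^{d(t-s)\Delta}\rho(s)\,ds
\]
has degree $-2a$. Its profile $\int_0^\infty e^{-a\tau}S^d_\tau\rho\,d\tau$ is the only solution of $(\cL_d+a)v=\rho$ with polynomial growth. For $d>0$, it is Lipschitz on $\Sigma$ for the parabolic distance. Let $G_d$ be the kernel of $e^{dt\Delta}$, and
\[
m_d(\rho)=\int_{\R^N}\rho(y)G_d(1,y)\,dy,\qquad \cM_d^\circ\rho=\cM_d\rho-\frac{m_d(\rho)}{a}\,\theta .
\]
By integration by parts, these definitions extend to $\rho=\partial_t\phi$, where $\phi$ has degree $-2a$ and $\|\phi\|<\infty$. The next lemma says that $\cM_d^\circ$ stays bounded as $a\to0$. In it, $\lesssim$ allows a factor $C(d+1/d)^C$, where $C$ depends only on $N$ and on the radii and orders of derivation involved.

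\begin{lem}\label{lem:lin}
Let $d>0$, $\rho=\partial_t\phi$ and $w=\cM_d^\circ\rho$.
\begin{enumerate}
\item[(i)] We have $|m_d(\rho)|+\|w\|+\|w\|_{C^{1/2}(\Sigma\setminus\Sigma_R)}\lesssim\|\phi\|$. If $d\ge1$, then $|m_d(\rho)|\le Cd\|\phi\|$. If $d\le1$ and $\phi(y)=0$ for $|y|\le1/2$, then $|m_d(\rho)|\le Ce^{-c/d}\|\phi\|$.
\item[(ii)] For $j\in\N$ and $R'>R$, we have $\|w\|_{C^{j+1/2}(\Sigma_{R'})}\lesssim\|\phi\|+\|\phi\|_{C^{j+1/2}(\Sigma_R)}$.
\item[(iii)] Suppose that, for some $\sigma>0$ and $\ell\in(0,10^{-4})$, we have on $\Sigma_3$
\[
|\phi(z)-\phi(z')|\le\sigma(|z-z'|+\ell)^{1/2},\qquad|\partial_t\phi|\le\sigma\ell^{-1/2}.
\]
Then $\|w\|_{C^{1/2}(\Sigma)}\lesssim\|\phi\|+\sigma$.
\item[(iv)] For every symmetric $\rho$ and every $r_0\in(0,1)$,
\begin{multline*}
|J_2w|+\sup_{|y|\le1}|y|^{-4}|w-J_2w|\\
\lesssim\|w\|_{L^\infty(\Sigma)}+|m_d(\rho)|+|J_2\rho|+\sup_{|y|\le r_0}|y|^{-5/2}|\rho-J_2\rho| .
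\end{multline*}
\end{enumerate}
\end{lem}

The proof is given in Appendix \ref{app:lin}.

\section{The reaction and an adequate change of unknowns}

\subsection{Choice of the reaction}
We take three large integers $K$, $L$, $M$, chosen in this order, and set
\begin{equation}\label{param}
\begin{gathered}
\eps=1/M,\qquad k=M^K,\qquad\eta=1/k,\qquad l=Lk,\qquad\nu=k+1+2l,\\
a=\eta^{5(2L+1)},\qquad p=1+1/a,\qquad g=\eps/a,\qquad\alpha_1=p-\nu-2g .
\end{gathered}
\end{equation}
The reaction is defined by the integer vectors
\begin{equation}\label{reaction}
\alpha=(\alpha_1,\ 0,\ \nu,\ g,\ g),\qquad\beta=(\alpha_1+k,\ 1,\ 0,\ g+l,\ g+l).
\end{equation}
Both have sum $p$. We take $d_2=\eps$. The coefficient $d_1$ will be chosen last and very small, and $d_3,d_4,d_5$ will be unknowns.

The symbols $O$, $o$ and $\asymp$ refer to the limit $M\to\infty$. We write $M^{O(1)}$ for a power of $M$ whose exponent does not depend on $K$ or $L$. Thus $\eta M^{O(1)}$ is as small a power of $M$ as we wish when $K$ is large, and $a$ is as small a power of $\eta$ as we wish when $L$ is large. On the other hand, $e^{-c/\eps}$ is smaller than every power of $a$.

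\subsection{The reduced system}
Given $\kappa>0$ and positive functions $B,Z,E_4,E_5$ of degree $-2a$, we define a rate factor and an equilibrium value by
\begin{equation}\label{HA}
H=\kappa\,\frac{Z^\nu(E_4E_5)^g}{\big(Z^\nu(E_4E_5)^g\big)(0)},\qquad\bar A=2\left(\frac{Z^\nu}{B(E_4E_5)^l}\right)^{1/k}.
\end{equation}
We also set
\[
F(A,\bar A,H)=aHA^{\alpha_1}\big(1-(A/\bar A)^k\big),
\]
and, for $m_4,m_5>0$,
\begin{equation}\label{mstar}
m_*=\nu^{-1}\big((2k)^k(l^2m_4m_5)^la^{k+1}\big)^{1/\nu}.
\end{equation}
By \eqref{param}, $m_*\asymp\eta^5$ as soon as $m_4\asymp m_5\asymp1$.

\begin{prop}\label{prop:red}
Let $\kappa,d_1,\dots,d_5>0$. Let $A,B,Z,E_4,E_5$ have degree $-2a$ and be continuous and positive on $\Sigma$. Put $\rho=F(A,\bar A,H)$ and $m_i=m_{d_i}(\rho)$. Assume that $m_4,m_5>0$, that $m_3=-m_*$, and that
\begin{equation}\label{red}
A=\cM_{d_1}\rho,\quad B=\cM_{d_2}\rho,\quad Z=\frac a{m_3}\cM_{d_3}\rho,\quad E_i=\frac a{m_i}\cM_{d_i}\rho\quad(i=4,5).
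\end{equation}
Then, for a suitable $s>0$,
\[
u=s\Big(kA,\ B,\ \frac{\nu m_*}aZ,\ \frac{lm_4}aE_4,\ \frac{lm_5}aE_5\Big)
\]
is a smooth solution of \eqref{RD} in $(-\infty,0)\times\R^N$.
\end{prop}

\begin{proof}
By \eqref{red}, $\partial_tu_i-d_i\Delta u_i=(\beta_i-\alpha_i)s\rho$. By \eqref{mstar}, $u^{\beta-\alpha}=(A/\bar A)^k$ for every $s$. Moreover $u^\alpha=c\,s^pHA^{\alpha_1}$, with $c>0$ independent of $s$. We choose $s$ so that $cs^{p-1}=a$, and we obtain $u^\alpha-u^\beta=s\rho$. Smoothness follows from parabolic regularity.
\end{proof}

\begin{rmk}
The following picture is not used in the proofs. The fuel $Z$ is consumed by the forward reaction, and yet it has to blow up with the other species. This is the condition $m_3<0$, which is the main difficulty. Since $\alpha_1$ is huge, $A$ jumps from about $1$ to about $2$ across a shrinking surface. Outside this surface the reaction is at equilibrium, and $A\approx2B^{-\eta}$. If $B$ depends on the direction, diffusion mixes it and lowers the mean of the convex function $B^{-\eta}$. The reaction then runs backward on average, at a rate proportional to $|x|^{-2}$. For large $d_3$ this contributes a negative multiple of $d_3^{-1}$ to $m_3$, whereas the front contributes only $O(d_3^{-N/2})$.
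\end{rmk}

\section{Main results}

We first state the existence of a self-similar solution, and then its consequence in bounded domains.

\begin{theo}\label{thm1}
Let $N\ge3$. There exist $K,L$ such that, for every large enough $M$, there are $d_1,\dots,d_5>0$ for which the system \eqref{RD} of the reaction \eqref{reaction} has a smooth solution $u^*$ in $(-\infty,0)\times\R^N$, of degree $-2/(p-1)$, with
\[
c\,(|t|+|x|^2)^{-\frac1{p-1}}\le u_i^*(t,x)\le C\,(|t|+|x|^2)^{-\frac1{p-1}},\qquad1\le i\le5,
\]
for some constants $c,C>0$.
\end{theo}

\begin{theo}\label{thm2}
Consider a system given by Theorem \ref{thm1}. Let $\Omega\subset\R^N$ be a smooth bounded domain, $x_0\in\Omega$, $1\le r<N(p-1)/2$, $\varsigma>0$, and let $\bar U\in L^\infty(\Omega)^5$ be nonnegative. There is a nonnegative $U_0\in L^\infty(\Omega)^5$ with $\|U_0-\bar U\|_{L^r}\le\varsigma$ such that the solution of \eqref{RD}--\eqref{BC} blows up at a time $T\le\varsigma$. More precisely,
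\[
\lim_{t\to T}\,(T-t)^{\frac1{p-1}}u_i(t,x_0)=u_i^*(-1,0)>0,\qquad1\le i\le5 .
\]
\end{theo}

Restarting at a time in $(0,T)$ gives blow-up from a smooth positive datum. Sections \ref{sec:ell}--\ref{sec:fix} prove Theorem \ref{thm1}, and Section \ref{sec:bounded} proves Theorem \ref{thm2}.

\section{Two catalysts produced on an ellipsoid}\label{sec:ell}

In this section we determine the leading-order shape of the front and the approximate values of $d_4$ and $d_5$. For $\delta\in[0,1)$, let
\[
P(y)=(1+\delta)y_1^2+y_2^2+\dots+y_N^2,\qquad\rho_0=\tfrac12\,y\cdot\nabla1_{\{P>1\}} .
\]
Thus $\rho_0$ is the Dirac mass at $1$ composed with $P$. For $X>0$ and $d=1/(4X)$, set
\[
V_X(y)=\frac1{m_d(\rho_0)}\int_0^\infty\big(S_\tau^d\rho_0(y)-S_\tau^d\rho_0(0)\big)\,d\tau .
\]
We have $\cL_dV_X=-1$ in $\{P<1\}$, so $V_X$ is analytic there.

\begin{prop}\label{prop:ell}
The Taylor series of $V_X$ at $0$ converges for $|y|<3$. There exist $\delta\in(0,1)$ and $X^*=(X_4^*,X_5^*)\in(0,\infty)^2$ with the following properties.
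\begin{enumerate}
\item[(i)] The map $\mathcal Q(X_4,X_5)=\frac12\big(V_{X_4}^{(2)}+V_{X_5}^{(2)}\big)-P$ vanishes at $X^*$, and $D\mathcal Q(X^*)$ is an isomorphism onto the symmetric quadratic forms.
\item[(ii)] Let $V=\frac12(V_{X_4^*}+V_{X_5^*})$ and
\[
\Pi=\sum_{j\ge2}\frac{V^{(2j)}}{(j-1)P^{j-1}} .
\]
Then $\Delta\Pi$ is not constant in $\R^N\setminus\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: An explicit formula.} Write $P=\sum q_iy_i^2$ and set
\[
P_\zeta(y)=\sum_i\frac{q_iy_i^2}{1+\zeta q_i},\qquad D(\zeta)=\prod_i(1+\zeta q_i)^{-1/2}.
\]
A Gaussian integration gives $e^{s\Delta}e^{-\zeta P/(4s)}=D(\zeta)e^{-\zeta P_\zeta/(4s)}$. We invert the Laplace transform. With $\mu=1/(e^\tau-1)$, this gives
\[
S_\tau^d\rho_0(y)=\frac{X(1+\mu)}{2\pi i}\int_{\operatorname{Re}\zeta=10}D(\zeta)\,e^{X\zeta}\,e^{\mu X\zeta(1-P_\zeta(y))}\,d\zeta .
\]
The integral converges absolutely because $N\ge3$. We move the contour to $\{-\frac12+re^{\pm3\pi i/4};\ r\ge0\}$. For small $y$, we have $\operatorname{Re}\,\zeta(1-P_\zeta(y))\le-c|\zeta|$ on it. Since $(1+\mu)\,d\tau=-d\mu/\mu$, the integral in $\tau$ is a Frullani integral. Moving the contour back, we find
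\begin{equation}\label{VX}
V_X(y)=-\big\langle\log(1-P_\zeta(y))\big\rangle_X,\qquad
\langle\psi\rangle_X:=\frac{\int_{\operatorname{Re}\zeta=10}\psi\,D\,e^{X\zeta}d\zeta}{\int_{\operatorname{Re}\zeta=10}D\,e^{X\zeta}d\zeta}.
\end{equation}
Hence $V_X^{(2j)}=\langle P_\zeta^j\rangle_X/j$. On this line $|P_\zeta(y)|\le|y|^2/10$, which proves the first assertion.

\textbf{Step 2: Proof of (i).} Let $\langle\cdot\rangle$ be the average of $\langle\cdot\rangle_{X_4}$ and $\langle\cdot\rangle_{X_5}$. Put
\[
s=\frac1{1+\zeta},\qquad s'=\frac1{1+(1+\delta)\zeta},\qquad\text{so that}\quad s-s'=\delta(1-s)s' .
\]
The equation $\mathcal Q=0$ reads $\langle s\rangle=\langle s'\rangle=1$. For $\delta\neq0$, an invertible linear combination turns it into
\begin{equation}\label{bal}
\langle s\rangle=1,\qquad\langle(1-s)s'\rangle=0 .
\end{equation}
Let $h=N/2$. For $\delta=0$, the inverse Laplace transform of $(1+\zeta)^{-h-j}$ gives
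\[
\langle s^j\rangle_X=\frac{X^j}{h(h+1)\cdots(h+j-1)} .
\]
Then \eqref{bal} becomes $X_4+X_5=2h$, $X_4^2+X_5^2=2h(h+1)$. This system has the nondegenerate positive solution $(h-\sqrt h,h+\sqrt h)$. The implicit function theorem gives (i) for small $\delta>0$.

\textbf{Step 3: Proof of (ii).} Let $\xi=(1+\delta)y_1^2/P(y)\in[0,1]$. By \eqref{VX}, $\Pi=P\,\psi(\xi)$ with
\[
\psi(\xi)=\sum_{j\ge2}\frac{\langle(\xi s'+(1-\xi)s)^j\rangle}{j(j-1)} .
\]
We compute
\[
\psi''(0)=\Big\langle\frac{(s-s')^2}{1-s}\Big\rangle=\delta^2\big\langle(1-s)s'^2\big\rangle
=\delta^2\Big(1-\frac{h^3+3h^2}{h(h+1)(h+2)}+O(\delta)\Big),
\]
which is positive for small $\delta>0$. If $\Delta\Pi$ were constant, then $\Pi$, which is homogeneous of degree two, would be a symmetric quadratic form. The function $\psi$ would then be affine, a contradiction.
\end{proof}

We fix $\delta$ and $X^*$. We also fix a closed ball $\mathcal B\subset(0,\infty)^2$ centred at $X^*$ on which
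\begin{equation}\label{newton}
|X-D\mathcal Q(X^*)^{-1}\mathcal Q(X)-X^*|\le\tfrac12|X-X^*| .
\end{equation}
For $X\in\mathcal B$ and $i=4,5$, we put $d_i=1/(4X_i)$. Let $c_0>0$ be such that $m_{d_i}(\rho_0)\ge2c_0$ on $\mathcal B$.

\section{The equation of the slow species}\label{sec:A}

Here we freeze the other species and solve the equation for $A$. Let $\cK$ be the closed convex set of all $\xi=(B,Z,E_4,E_5,\kappa,X,d_3)\in\cY^4\times\R^4$ such that
\begin{gather}
\|B\|_\cY\le M^{c_1},\quad\min_\Sigma B\ge\tfrac12,\quad\|Z-\theta\|_\cY\le a^{1/2},\quad\|E_i-\theta\|_\cY\le c_2a,\quad|\kappa-1|\le a,\label{K1}\\
X\in\mathcal B,\qquad\eta^{-3}\le d_3\le\eta^{-6}.\label{K2}
\end{gather}
The constants $c_1,c_2$ depend only on $N$ and are fixed in the proof of Proposition \ref{prop:fix}. We set
\[
U=\frac1{2a}\log\frac{E_4E_5}{(E_4E_5)(0)},\qquad\mathcal A(B)=2\theta\,(B/\theta)^{-\eta}.
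\]
By \eqref{HA}, uniformly on $\cK$,
\begin{equation}\label{bath}
\begin{gathered}
\|U\|_\cY\le C,\qquad\|H-1-2\eps U\|_\cY\le C\eps^2,\\
\|\bar A-2\|_\cY\le\eta M^{O(1)},\qquad\|\bar A-\mathcal A(B)\|_{L^\infty(\Sigma)}\le Ca^{1/2}.
\end{gathered}
\end{equation}

\subsection{A right inverse, uniform in the diffusion coefficient}
Let $r_0\in(0,1/4)$ and $\Lambda\ge1$. Let $\chi$ be a smooth radial cut-off, equal to $1$ for $|y|\le r_0/2$ and to $0$ for $|y|\ge r_0$. Set
\[
\varpi(y)=|y|^{5/2}\max\big(1,(|y|/r_0)^\Lambda\big).
\]
Let $\cW$ be the space of continuous symmetric functions $G$ such that $G/\varpi\to0$ at $0$ and at infinity, with the norm $\sup|G|/\varpi$.

\begin{lem}\label{lem:R}
There is $C_0=C_0(N)$ with the following property. For $d\ge0$ small enough, depending on $r_0$ and $\Lambda$, there are bounded linear maps $\mathcal R_d$ from $\cW$ to $\cW$, and $q_d$ from $\cW$ to the symmetric quadratic forms, such that
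\[
(\cL_d-1)\mathcal R_dG=G+\chi\,q_dG,\qquad
\|\mathcal R_dG\|_\cW\le C_0\Big(\sup_{|y|\le r_0}\frac{|G|}\varpi+\frac1\Lambda\sup_{|y|\ge r_0}\frac{|G|}\varpi\Big).
\]
They are strongly continuous in $d$, and $q_0=0$.
\end{lem}

The proof is given in Appendix \ref{app:R}.

\subsection{Construction of $A$}
We prescribe the Taylor polynomial of $A$, at the price of a polynomial error $\lambda$ which will be removed later. Let $\tilde A=\min(\max(A,0),3\theta)$.

\begin{prop}\label{prop:A}
There is $r_0$, depending only on $N$, such that for large $M$ there are $\Lambda$ and $d_0>0$ with the following property. For $(d,\xi)\in[0,d_0]\times\cK$, there exist $v\in\cW$ with $\|v\|_\cW\le1$ and a symmetric polynomial $\lambda$ of degree at most two, both continuous in $(d,\xi)$, such that $A=1+a(P+v)$ solves
\begin{equation}\label{eqA}
(\cL_d+a)A=\rho,\qquad\rho:=F(\tilde A,\bar A,H)+a\chi\lambda .
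\end{equation}
The polynomial $\lambda$ is bounded uniformly in $(d,\xi)$. For $d=0$,
\begin{equation}\label{lambda}
\lambda(0)=1-\kappa+o(a),\qquad\lambda^{(2)}=2\eps\,(P-U^{(2)})+O(\eps^2).
\end{equation}
\end{prop}

\begin{proof}
Equation \eqref{eqA} reads $(\cL_d-1)v=\Phi(y,v)+\chi\lambda$, where
\[
\Phi(y,v)=a^{-1}F(\tilde A,\bar A,H)-1-(1+a)(P+v)+d\Delta P .
\]
Let $\Phi_0=\Phi(\cdot,0)$. For $|y|\le r_0$ and $|v|\le|y|^{5/2}$, the truncation is inactive. There the term $(A/\bar A)^k$, its Taylor polynomial and its Taylor remainder all carry a factor $2^{-k}M^{O(1)}$. Since $a\alpha_1=1+a-2\eps-a\nu$ and $H(0)=\kappa$, we deduce from \eqref{bath} that
\[
\Phi_0(0)=\kappa-1+d\Delta P+o(a),\qquad\Phi_0^{(2)}=2\eps(U^{(2)}-P)+O(\eps^2).
\]
In the same region, $|\Phi_0-J_2\Phi_0|\le C|y|^3$ and $|\partial_v\Phi|\le Cr_0^2+o(1)$, with $C=C(N)$. For $|y|\ge r_0$ and all $v$, the truncation gives $|\Phi_0|\le C_M|y|^{5/2}$, and $\Phi$ is $C_M$-Lipschitz in $v$.

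We choose $r_0$ small, then $M$ large, then $\Lambda\gg C_M$, and then $d_0$ small. By Lemma \ref{lem:R}, the map
\[
v\longmapsto\mathcal R_dG,\qquad G=\Phi(\cdot,v)-\chi J_2\Phi_0,
\]
sends the unit ball of $\cW$ into itself and is $\frac12$-Lipschitz. For fixed $v$ it is continuous in $(d,\xi)$, and hence so is its fixed point. We take $\lambda=q_dG-J_2\Phi_0$.
\end{proof}

The function $\rho$, extended with degree $-2-2a$, is bounded on $\Sigma$ by $e^{C/a}$. In particular $A=\cM_d\rho$. We also have
\begin{equation}\label{core}
|J_2\rho|+\sup_{|y|\le r_0}|y|^{-5/2}|\rho-J_2\rho|\le Ca .
\end{equation}

\subsection{The ignition front}
For $d=0$, equation \eqref{eqA} is an ordinary differential equation along each ray, and $\rho=\partial_tA$.

\begin{prop}\label{prop:front}
Let $d=0$ and $\xi\in\cK$. Then $\theta/2\le A\le5\theta/2$. There is a function $\Theta(x)$, homogeneous of degree two, with $\Theta=P+O(\eps)$ on the unit sphere, such that
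\[
A^\flat:=A\ \text{ where }|t|>\Theta(x),\qquad A^\flat:=2\theta\ \text{ where }|t|\le\Theta(x)
\]
has the following properties.
\begin{enumerate}
\item[(i)] $A^\flat$ is nondecreasing in $t$, $\rho(y)\ge(1-o(1))a$ for $|y|\le r_0$, and
\[
\|A^\flat-1-1_{\{|t|<\Theta\}}\|\le Ca .
\]
\item[(ii)] $|A-\bar A|\le a^4$ on $\Sigma\cap\{|t|\le(1-a)\Theta\}$, and $\|A-A^\flat\|\le\eta M^{O(1)}$.
\item[(iii)] Both $A$ and $A-A^\flat$ satisfy the hypothesis of Lemma \ref{lem:lin}(iii), with $\sigma=\eta M^{O(1)}$ and $\ell=e^{-1/a^2}$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: Before ignition.} We follow a ray from $y=0$ as long as $A\le3/2$ and $|y|\le2$. Set
\[
I=A^{1-\alpha_1},\qquad\gamma=2\eps+a\nu,\qquad\hat H=H\big(1-(A/\bar A)^k\big)+\chi\lambda A^{-\alpha_1}.
\]
Then $\rho=aA^{\alpha_1}\hat H$ and
\begin{equation}\label{odeI}
\tfrac12\,y\cdot\nabla I=(1-\gamma)(I-\hat H).
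\end{equation}
Here $(A/\bar A)^k\le(4/5)^k$. By \eqref{bath} and \eqref{lambda}, $\hat H=1+O(\eps)$ and $|\hat H-J_2\hat H|\le C\eps|y|^{5/2}$. Since $I=1-(1-\gamma)P+O(|y|^{5/2})$ near $0$, integrating \eqref{odeI} gives
\begin{equation}\label{I}
I(y)=1-(1-\gamma)P(y)-(1-\gamma)\int_0^1s^{\gamma-2}(\hat H-J_2\hat H)(\sqrt s\,y)\,ds .
\end{equation}
Thus $I=1-P+O(\eps)$. As $I>0$, the value $A=3/2$ is reached on each ray. At the first such point $I\le e^{-c/a}$, so $P=1+O(\eps)$ there. We define $\Theta$ by requiring that this point be $x/\sqrt{\Theta(x)}$.

Before this point $\rho>0$, and $A\ge1$ for $|y|\le r_0$. This gives the first two statements of (i). By \eqref{odeI}, $I$ is at least a constant times the radial distance $\varrho$ to this point. Hence $|A-1|\le Ca(1+|\log\varrho|)$, which completes the proof of (i).

\textbf{Step 2: After ignition.} Let $|x|=1$ and $t\ge-\Theta(x)$. Then $\partial_tA=F$ has the sign of $\bar A-A$, and $\bar A=2+o(1)$. Hence $A$ remains in $[5/4,9/4]$, and the truncation is inactive. Whenever $|A-\bar A|\ge a^5$, the function $A$ moves toward $\bar A$ at a speed at least $e^{c/a}$. On a time interval of length $a^{20}$, the oscillation of $\bar A$ is at most $a^5$, by \eqref{bath}. Therefore $|A-\bar A|\le3a^5$ at the end of each such interval. This proves the first estimate of (ii). The second follows from \eqref{bath}, since the remaining layer has measure $O(a)$.

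\textbf{Step 3: H\"older estimate.} Near $\bar A=2$, $H=1$, and for $|A-\bar A|\le2a^4$, direct differentiation gives
\[
\partial_AF\le-e^{c/a},\qquad|\partial_{\bar A}F|\le2|\partial_AF|,\qquad|\partial_HF|\le a|\partial_AF| .
\]
Let $z=(t,x)$ and $z'=(t',x')$ belong to $\Sigma_3$. For $-1/20\le s\le0$, set $Y(s)=A(t+s,x)-A(t'+s,x')$. By Step 2 and convexity, the three bounds hold on the segment joining the two values of $(A,\bar A,H)$. Hence
\[
Y'=-\omega(s)\big(Y-Y_1(s)\big),\qquad\omega\ge e^{c/a},\qquad|Y_1|\le\eta M^{O(1)}|z-z'|^{1/2}.
\]
It follows that $|Y(0)|\le\eta M^{O(1)}|z-z'|^{1/2}+\exp(-e^{c/a}/20)$. Since $|\partial_tA|\le e^{C/a}$, and $A^\flat=2\theta$ on $\Sigma_3$, we obtain (iii).
\end{proof}

We record a consequence. Let $B_0=\cM_\eps\partial_tA^\flat$. By (i), $\partial_tA^\flat$ dominates $(1-o(1))a|t|^{-1-a}1_{\{|x|\le r_0\sqrt{|t|}\}}$, and therefore $B_0\ge1-o(1)$ on $\Sigma$. By \eqref{core} near $y=0$, and an integration by parts elsewhere,
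\[
|m_\eps(\partial_tA^\flat)|+|m_\eps(\rho)|\le Ca+Ce^{-c/\eps}\le C'a .
\]
Finally, $A-A^\flat$ vanishes for $|y|\le1/2$. Lemma \ref{lem:lin} then yields
\begin{equation}\label{B0}
\begin{gathered}
1-o(1)\le B_0\le M^{O(1)}\ \text{ on }\Sigma,\qquad\|B_0\|_{C^{9/2}(\Sigma_2)}\le M^{O(1)},\\
\|\cM_\eps\rho-B_0\|_{L^\infty(\Sigma)}\le\eta M^{O(1)} .
\end{gathered}
\end{equation}

\section{The fixed-point argument}\label{sec:fix}

This section completes the proof of Theorem \ref{thm1}.

\subsection{The map}
Let $(d,\xi)\in[0,d_0]\times\cK$, and let $\rho,\lambda$ be given by Proposition \ref{prop:A}. Put $m_3=m_{d_3}(\rho)$ and $m_i=\max(m_{d_i}(\rho),c_0)$ for $i=4,5$. Define $m_*$ by \eqref{mstar}. We define $\Xi_d(\xi)=\xi'$ by
\begin{gather*}
B'=\cM_\eps\rho,\qquad Z'=\theta-\frac a{m_*}\cM_{d_3}^\circ\rho,\qquad E_i'=\theta+\frac a{m_i}\cM_{d_i}^\circ\rho,\qquad\kappa'=\kappa+\lambda(0),\\
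X'=\operatorname{pr}\Big(X+\frac1{2\eps}D\mathcal Q(X^*)^{-1}\lambda^{(2)}\Big),\qquad d_3'=\operatorname{pr}\,(d_3-m_3-m_*).
\end{gather*}
Here $\operatorname{pr}$ is the nearest-point projection onto the corresponding set in \eqref{K2}.

\begin{prop}\label{prop:fix}
For small $d>0$, the map $\Xi_d$ has a fixed point. Along a sequence $d\to0$, these points converge to a fixed point of $\Xi_0$.
\end{prop}

\begin{proof}
For fixed $M$, the function $\rho$ is bounded on $\Sigma$ uniformly in $(d,\xi)$. Hence $B',Z',E_i'$ are uniformly Lipschitz on $\Sigma$. By \eqref{core} and Lemma \ref{lem:lin}(iv), their Taylor remainders are uniformly $O(|y|^4)$. So the range of $\Xi$ lies in a compact convex set $\mathcal C$. The profile of $\rho$ depends continuously on $(d,\xi)$, locally uniformly in $y$. By dominated convergence and compactness, $\Xi$ is jointly continuous.

We claim that $\Xi_0(\xi)$ satisfies \eqref{K1} with a margin. We apply Lemma \ref{lem:lin}(iii) and (iv) to $\phi=A$. We use $\|A\|\le C$, $\sigma\le1$, \eqref{core}, $|m_\eps(\rho)|\le Ca$ and $m_*\asymp\eta^5$. This gives
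\[
\|B'\|_\cY\le M^C,\qquad\|E_i'-\theta\|_\cY\le Ca,\qquad\|Z'-\theta\|_\cY\le a\,\eta^{-C},
\]
where $C$ depends only on $N$. We choose $c_1,c_2>C$, and $L$ so large that $a\eta^{-C}\le a^{1/2}/2$. By \eqref{B0}, $B'\ge3/4$. By \eqref{lambda}, $|\kappa'-1|\le a/2$. The claim follows.

By uniform continuity, $\Xi_d$ maps the nonempty compact convex set $\cK\cap\mathcal C$ into itself when $d$ is small. Schauder's theorem and compactness conclude the proof.
\end{proof}

It remains to show that the projections are inactive. In the next two subsections, $\xi$ is any fixed point of $\Xi_0$, and all estimates are uniform with respect to it.

\subsection{The shape of the front}

\begin{prop}\label{prop:shape}
For large $M$, the point $X$ is interior to $\mathcal B$, we have $m_{d_i}(\rho)>c_0$ for $i=4,5$, and $\lambda=0$. Moreover, uniformly on the unit sphere,
\begin{equation}\label{Theta}
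\Theta=(1-2\eps)P+2\eps\,\Pi+o(\eps).
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:front}, as $M\to\infty$, the profile $A$ stays bounded and tends to $1+1_{\{P>1\}}$ in $L^1_{loc}$. Thus $\rho=\frac12y\cdot\nabla A+aA$ tends to $\rho_0$ in the sense of tempered distributions. In particular $m_{d_i}(\rho)=m_{d_i}(\rho_0)+o(1)>c_0$, and so $E_i=a\cM_{d_i}\rho/m_i$.

Locally in $y$, we have $|S^{d_i}_\tau\rho|\le C\tau^{-1/2}$ for $\tau\le1$, and $|\nabla S_\tau^{d_i}\rho|\le Ce^{-\tau/2}$ for $\tau\ge1$. By dominated convergence,
\[
U-\tfrac12(V_{X_4}+V_{X_5})\longrightarrow0
\]
pointwise. Since $\|U\|_\cY\le C$, the convergence is locally uniform. It also holds for the Taylor polynomials, and for the remainders divided by $|y|^{5/2}$.

By \eqref{lambda}, the equation for $X$ becomes
\[
X=\operatorname{pr}\big(X-D\mathcal Q(X^*)^{-1}\mathcal Q(X)+o(1)\big).
\]
By \eqref{newton}, $X=X^*+o(1)$. The projection is therefore inactive, and $\lambda^{(2)}=0$. The equation for $\kappa$ gives $\lambda(0)=0$.

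Let $V$ be the Taylor series of Proposition \ref{prop:ell}(ii). Up to the front, which is at distance $O(\eps)$ from $\{P=1\}$, we now have
\[
\hat H-J_2\hat H=2\eps(V-J_2V)+o(\eps)|y|^{5/2}.
\]
Then \eqref{I} gives
\[
I=1-(1-2\eps)P-2\eps\sum_{j\ge2}\frac{V^{(2j)}}{j-1}+o(\eps).
\]
We evaluate this at $y=x/\sqrt{\Theta(x)}$, where $I=o(\eps)$, and we multiply by $\Theta(x)=P(x)+O(\eps)$.
\end{proof}

\subsection{The backward reaction}
The next result is the heart of the proof.

\begin{prop}\label{prop:back}
If $K$, then $L$, then $M$ are large enough, we have $\eta^{-3}<d_3<\eta^{-6}$.
\end{prop}

\begin{proof}
\textbf{Step 1: The final mixture is not radial.} Let $b=B_0(0,\cdot)$. Let $\mathcal J$ be the mean of $|\nabla_{\mathbb S}\log b|^2$ over the unit sphere $\mathbb S$. We claim that
\begin{equation}\label{J}
\mathcal J\ge M^{-O(1)} .
\end{equation}
The function $\Delta\Pi$ is homogeneous of degree zero and is not constant. So there is $\varphi\in C_c^\infty(\{1<|x|<2\})$, with zero spherical means, such that $\int\varphi\Delta\Pi=1$. Since $A^\flat(0,\cdot)$ is radial, an integration by parts in time gives
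\[
\int b\,\varphi=\int_0^\infty\!\!\int A^\flat(-s,x)\,\partial_s\big(e^{\eps s\Delta}\varphi\big)(x)\,dx\,ds .
\]
As $\int\varphi=0$, the kernel is bounded by $M^{O(1)}(1+s+|x|^2)^{-(N+3)/2}$. By Proposition \ref{prop:front}(i) and homogeneity, replacing $A^\flat(-s,x)$ by $1+1_{\{s<\Theta(x)\}}$ costs at most $aM^{O(1)}$. Hence
\[
\int b\,\varphi=\int\big(e^{\eps\Theta(x)\Delta}\varphi\big)(x)\,dx+O(aM^{O(1)}).
\]
The region $|x|\ge3$ contributes $O(e^{-c/\eps})$. In the remaining ball we use Taylor's formula and obtain
\[
\int b\,\varphi=\eps\int\Theta\,\Delta\varphi+\frac{\eps^2}2\int\Theta^2\,\Delta^2\varphi+O(\eps^3).
\]
Since $\Delta P$ and $\Delta^2(P^2)$ are constant, $\int P\Delta\varphi=\int P^2\Delta^2\varphi=0$. By \eqref{Theta},
\[
\int b\,\varphi=2\eps^2+o(\eps^2).
\]
Poincar\'e's inequality gives $\|\nabla_{\mathbb S}b\|_{L^2(\mathbb S)}\ge c\eps^2$. As $b\le M^{O(1)}$ on $\mathbb S$, \eqref{J} follows.

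\textbf{Step 2: A smooth approximation of $A$ behind the front.} At a fixed point, $B=\cM_\eps\partial_tA$. Starting from $A_0=A^\flat$ and $B_0$, we define for $0\le j<40$
\[
A_{j+1}=A\ \text{ for }|y|<2,\qquad A_{j+1}=\mathcal A(B_j)\ \text{ for }|y|\ge2,\qquad B_{j+1}=\cM_\eps\partial_tA_{j+1}.
\]
The functions $A_j-A^\flat$ and $A_j-A$ vanish for $|y|\le1/2$. Lemma \ref{lem:lin}(i) and (ii) therefore apply to them with $\cM_\eps$ in place of $\cM_\eps^\circ$. Let $R_j=3-2^{-j}$. By induction from \eqref{B0} and Proposition \ref{prop:front}(ii),
\begin{equation}\label{iter}
\begin{gathered}
\|A_{j+1}-A^\flat\|+\|A_{j+1}-2\theta\|_{C^{9/2}(\Sigma_{R_j})}\le\eta M^{O(1)},\\
\|B_{j+1}-B_0\|_{L^\infty(\Sigma)}+\|B_{j+1}-B_0\|_{C^{9/2}(\Sigma_{R_{j+1}})}\le\eta M^{O(1)} .
\end{gathered}
\end{equation}
In particular $B_j\ge1/2$. For $|y|\ge2$, we have $A=\mathcal A(B)+O(a^{1/2})$, by \eqref{bath} and Proposition \ref{prop:front}(ii). Moreover $\mathcal A$ is $C\eta$-Lipschitz on $\{B\ge1/2\}$. Therefore
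\[
\|A_{j+1}-A\|\le C\eta\|B_j-B\|+Ca^{1/2}\le\eta M^{O(1)}\|A_j-A\|+Ca^{1/2}.
\]
For $K$ and $L$ large, this gives $\|A_{40}-A\|\le\eta^{20}$.

On $\Sigma_3$, the estimates \eqref{iter} give $|\partial_t^2A_{40}|\le1$ and
\[
\partial_tA_{40}=\partial_t\mathcal A(B_{39})=-2\eta\,\frac{\partial_tB_0}{B_0}+O(\eta^2M^{O(1)}).
\]
There we also have $\partial_tB_0=\eps\Delta B_0+O(a)$. As $b$ is homogeneous of degree $-2a$, an integration by parts on $\mathbb S$ shows that the mean of $\Delta b/b$ is $\mathcal J+O(a)$. The mean $\mu$ of $\partial_tA_{40}(0,\cdot)$ over $\mathbb S$ is thus
\[
\mu=-2\eta\eps\mathcal J+O(\eta^2M^{O(1)}).
\]
By \eqref{J}, for $K$ large,
\begin{equation}\label{mu}
-1\le\mu\le-\eta^{5/4}.
\end{equation}

\textbf{Step 3: The sign of $m_3$.} By Lemma \ref{lem:lin}(i),
\[
m_3=m_{d_3}(\partial_tA_{40})+O(\eta^{14}).
\]
We split the integral with a radial cut-off $\zeta$, equal to $0$ for $|y|\le3$ and to $1$ for $|y|\ge4$. After an integration by parts, the inner part is $O(d_3^{-N/2})$. For $|y|\ge3$, homogeneity gives
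\[
\partial_tA_{40}(-1,y)=|y|^{-2-2a}\big(\partial_tA_{40}(0,y/|y|)+O(|y|^{-2})\big).
\]
Since $N\ge3$, we obtain
\[
m_3=\mu\int\zeta(y)\,|y|^{-2-2a}G_{d_3}(1,y)\,dy+O(d_3^{-3/2})+O(\eta^{14}),
\]
and the integral is comparable to $1/d_3$.

Recall that $m_*\asymp\eta^5$. If $d_3=\eta^{-3}$, then \eqref{mu} gives $m_3\le-c\eta^{17/4}+C\eta^{9/2}<-m_*$, so $d_3'>d_3$. If $d_3=\eta^{-6}$, then $|m_3|\le C\eta^6<m_*$, so $d_3'<d_3$. Both cases contradict $d_3'=d_3$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm1}}
Fix $K,L,M$ as above. Consider the fixed points of Proposition \ref{prop:fix}, with $d\to0$, and their limit.

The corresponding functions $A$ converge locally uniformly in $\{t<0\}$. For $|x|=1$ and $t_1<t\le0$, the uniform bound on $\rho$ gives
\[
A(t,x)=\big(e^{d(t-t_1)\Delta}A(t_1)\big)(x)+O(|t_1|),
\]
uniformly in $d$. So the convergence is uniform on $\Sigma$. By Proposition \ref{prop:front}, $\theta/4\le A<3\theta$ for small $d$, and $\tilde A=A$.

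The strict conditions in Propositions \ref{prop:shape} and \ref{prop:back} also persist for small $d$. We choose one such $d>0$ and set $d_1=d$. The projections are inactive, so $\lambda=0$ and $m_3=-m_*$. Moreover $m_i=m_{d_i}(\rho)>0$ for $i=4,5$. The equations for $B,Z,E_4,E_5$, together with \eqref{eqA}, are now exactly \eqref{red}. All five functions are comparable to $\theta$, and $a=1/(p-1)$. Proposition \ref{prop:red} concludes the proof. \qed

\section{Back to bounded domains}\label{sec:bounded}

We now deduce Theorem \ref{thm2}. The system is fixed from now on, and $D=\operatorname{diag}(d_i)$. Since $f$ is homogeneous of degree $p$, we have $|f'(u^*)|\le C(|t|+|x|^2)^{-1}$. For functions on $(-T,0)\times\R^N$, we write $[w]_b=\sup|t|^b|w|$.

\begin{lem}\label{lem:dich}
There exist $b\in(0,a/2)$ and $C>0$ such that, for every $T>0$, there is a linear map $G\mapsto w$ with
\[
\partial_tw-D\Delta w-f'(u^*)w=G\ \text{ in }(-T,0)\times\R^N,\qquad[w]_b\le C[G]_{1+b}.
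\]
\end{lem}

\begin{proof}
By scaling, we may take $T=1$. For $G=0$, let $\mathcal S$ be the operator $w(-1,\cdot)\mapsto w(-1/4,\cdot/2)$ on $L^\infty(\R^N)^5$. By Duhamel's formula, $\mathcal S$ is the sum of a contraction and of a second operator. The latter sends the unit ball to uniformly Lipschitz functions which tend to zero uniformly at infinity, so it is compact. The spectrum of $\mathcal S$ outside the closed unit disc is thus discrete. We choose $b\in(0,a/2)$ so that it does not meet the circle of radius $4^b$.

For general $G$, the functions $w_j=w(-4^{-j},2^{-j}\cdot)$ must satisfy
\[
w_{j+1}=\mathcal Sw_j+G_j,\qquad\|G_j\|_\infty\le C4^{bj}[G]_{1+b},
\]
where $G_j$ depends linearly on $G$. We solve forward from $j=0$ on the spectral subspace inside the circle, and backward from $j=\infty$ on the one outside. This gives $\|w_j\|_\infty\le C4^{bj}[G]_{1+b}$. Intermediate times follow from Duhamel's formula.
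\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $x_0=0$. We work on the time interval $(-T,0)$. Let $\psi\in C_c^\infty(\Omega;[0,1])$ be equal to $1$ near $0$. We look for
\[
u=\psi\,(u^*+w)+v .
\]
Here $w$ is defined on $\R^N$. The function $v$ is defined on $\Omega$ and extended by zero, with $\partial_{\mathbf n}v=0$ and $v(-T)=\bar U$. It suffices to solve
\begin{align*}
\partial_tw-D\Delta w-f'(u^*)w&=f(u^*+w+v)-f(u^*)-f'(u^*)w,\\
\partial_tv-D\Delta v&=f(u)-\psi f(u^*+w+v)\\
&\qquad+2D\operatorname{div}\big((u^*+w)\nabla\psi\big)-D(u^*+w)\Delta\psi .
\end{align*}
Let $\Gamma=\|\bar U\|_\infty+1$, and consider the set $\{[w]_b\le1,\ \|v\|_\infty\le\Gamma\}$. For small $T$, the first right-hand side is bounded by $C|t|^{-1}|v|+C|t|^{a-1}|w|^2$. Lemma \ref{lem:dich} gives a new function $\hat w$ with
\begin{equation}\label{what}
[\hat w]_b\le CT^b\Gamma+CT^{a-b}[w]_b^2,
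\end{equation}
where $C$ does not depend on $\psi$.

The second right-hand side vanishes near $0$, and $u^*$ is bounded elsewhere. So it is the sum of a term $O(|t|^{-bp})$ and of the divergence of a compactly supported field $O(|t|^{-b})$. Note that $bp<1$. The Neumann heat semigroup gives a new function $\hat v$ with
\[
\|\hat v\|_\infty\le\|\bar U\|_\infty+C_\psi\big(T^{1-bp}+T^{1/2-b}\big).
\]
The same computations apply to differences, and give Lipschitz constants which tend to zero with $T$. For small $T$, the contraction principle provides a solution.

By \eqref{what}, $|w(-T)|\le2C\Gamma$ when $T$ is small. We choose the support of $\psi$ so small that $u_i^*(-T,\cdot)\ge2C\Gamma$ on it for every $i$ and all small $T$. Then $U_0:=u(-T)$ satisfies
\[
0\le U_0-\bar U\le2\psi\,u^*(-T)\le C\psi\,|x|^{-2a}.
\]
Since $2ar<N$, the $L^r$ norm of $U_0-\bar U$ is at most $\varsigma$ when the support is small enough.

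The function $u$ is bounded on $[-T,t_1]\times\Omega$ for every $t_1<0$, so it is the solution issued from $U_0$. Finally, $u(t,0)=|t|^{-a}u^*(-1,0)+O(|t|^{-b})$, with $b<a$. A translation in time concludes the proof.
\end{proof}

\section{Comments}

\subsection{Consequences}
The renormalized solutions of \cite{F} can become unbounded, even for a single reaction and smooth positive data. Indeed, they coincide with the classical solution as long as the latter exists \cite{F2}.

The controllability theorem of \cite{LB} is set in a small $L^\infty$ neighbourhood of a stationary state. The order $p$ in Theorem \ref{thm1} is arbitrarily large. Hence, for each $r<\infty$, Theorem \ref{thm2} gives a reaction for which no $L^r$ neighbourhood of a nonnegative stationary state consists only of data with a global free solution. Our singular solutions are obtained by adjusting unstable directions, and we do not claim that they are stable. In particular, the proof does not say whether a localized control can prevent the blow-up.

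\subsection{Limits of the construction}
The order $p$ is very large and we have not made it explicit. Three species appear on both sides of the reaction, which \eqref{RD} allows. The assumption $N\ge3$ is essential in Step 3 of Proposition \ref{prop:back}.

\begin{op}
Can a solution of \eqref{RD}--\eqref{BC} blow up when $N\le2$? Can it blow up when $\alpha_i\beta_i=0$ for every $i$?
\end{op}

\appendix
\section{Proofs of the linear lemmas}

\subsection{Proof of Lemma \ref{lem:lin}}\label{app:lin}
We have
\[
m_d(\partial_t\phi)=\int\phi(y)\Big(\frac{|y|^2}{4d}-\frac N2+a\Big)G_d(1,y)\,dy .
\]
By homogeneity, $\int_{|y|\le R}|\phi|\,dy\le CR^{N+2}\|\phi\|$ for $R\ge1$. This gives the three bounds on $m_d$.

The function $\cM_d\partial_t\phi$ is the space-time convolution of $\phi$ with the singular kernel $\partial_tG_d$. We split $\phi$ at time $-10$. The recent part contributes $\lesssim\|\phi\|$ in $L^{2N}(\Sigma)$, by maximal regularity \cite[Chapter IV]{LSU} and Gaussian decay. The remote part is smooth on $\{-4\le t\le0,\ |x|\le2\}$. Its first derivatives there are $\lesssim\|\phi\|$, because differentiating the kernel makes the time integral converge uniformly in $a$. Its value at $(0,0)$ is
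\[
\int_{10}^\infty s^{-1-a}\,ds\int\phi(y)\,\partial_tG_d(1,y)\,dy,
\]
which differs from $m_d/a$ by a quantity $\lesssim\|\phi\|$. As $\theta=1+O(a)$ on $\Sigma$, we get $\|w\|\lesssim\|\phi\|$.

The profile of $w$ solves
\[
(\cL_d+a)w=\operatorname{div}\big(\tfrac12y\,\phi\big)+\big(a-\tfrac N2\big)\phi-\frac{m_d}a(\cL_d+a)\theta ,
\]
where the last term is smooth, and bounded uniformly in $a$. The interior $W^{1,2N}$ estimate and Morrey's embedding complete the proof of (i). Part (ii) is the interior Schauder estimate for the same singular integral \cite[Chapter IV]{LSU}.

For (iii), we apply a mollifier of parabolic size $\ell$, supported in the past, to the local equation for $w$. The mollified function $\phi_\ell$ has H\"older seminorm at most $C\sigma$. The interior Schauder estimate then gives $\|w_\ell\|_{C^{1/2}(\Sigma_4)}\lesssim\|\phi\|+\sigma$. On the other hand, the bound on $\partial_t\phi$ shows that $w$ is Lipschitz near $\Sigma_4$, with a constant $\lesssim\|\phi\|+\sigma\ell^{-1/2}$. Hence $\|w-w_\ell\|_{C^{1/2}(\Sigma_4)}\lesssim\|\phi\|+\sigma$. We conclude with (i).

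Part (iv) is the pointwise Schauder estimate at $y=0$ for the elliptic operator $\cL_d+a$, see \cite{H}. A right-hand side with a Taylor expansion of order $5/2$ gives a solution with a Taylor expansion of order $9/2$. The cubic term vanishes by symmetry. The polynomial dependence of all constants on $d$ and $1/d$ follows by rescaling. \qed

\subsection{Proof of Lemma \ref{lem:R}}\label{app:R}
We set
\[
\hat{\mathcal R}_dG=\int_0^\infty e^\tau(1-J_2)S^d_\tau G\,d\tau,\qquad
\hat q_dG=-d\int_0^\infty e^\tau\,\Delta\big[(S_\tau^dG)^{(4)}\big]\,d\tau,\qquad\hat q_0=0 .
\]
By linearity, we may assume that $|G|\le|y|^{5/2}+\Lambda r_0^{-\Lambda}|y|^{\Lambda+5/2}$. Let $0<s\le d$, with $d$ small in terms of $r_0$ and $\Lambda$. For $|x|\le\sqrt s$, the derivatives of $e^{s\Delta}G$ of order $j\le4$ are bounded by $Cs^{(5/2-j)/2}$. We use Taylor's formula for $|x|\le\sqrt s$. For $|x|\ge\sqrt s$, we use $e^{s\Delta}|x|^m\le2|x|^m+C_ms^{m/2}$. This gives
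\[
|(1-J_2)e^{s\Delta}G(x)|\le C(N)|x|^{5/2}+2\Lambda r_0^{-\Lambda}|x|^{\Lambda+5/2}.
\]
We put $x=e^{-\tau/2}y$ and integrate. The second term gains a factor $2/\Lambda$, so $|\hat{\mathcal R}_dG|\le C(N)\varpi$. The bound on the fourth derivatives gives $|\hat q_dG|\le Cd^{1/4}$.

For a smooth even function $v$, we have
\[
\cL_d(1-J_2)v=(1-J_2)\cL_dv-d\,\Delta v^{(4)} .
\]
An integration by parts in $\tau$ then gives $(\cL_d-1)\hat{\mathcal R}_dG=G+\hat q_dG$.

If $G$ has compact support in $\R^N\setminus\{0\}$, then $|\hat{\mathcal R}_dG|\le C_G\min(|y|^4,|y|^{9/4})$, and $\hat{\mathcal R}_dG(y)$ is continuous in $(d,y)$. By density, $\hat{\mathcal R}_d$ maps $\cW$ into $\cW$ and is strongly continuous in $d\ge0$. The same argument gives the strong continuity of $\hat q_d$. Finally, the operator $\mathcal I_d=1+(1-\chi)\hat q_d$ tends to the identity in norm as $d\to0$. We take $\mathcal R_d=\hat{\mathcal R}_d\mathcal I_d^{-1}$ and $q_d=\hat q_d\mathcal I_d^{-1}$. \qed

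\end{document}
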